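\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\step}[1]{\medskip\noindent{\sc Step} #1.}

\begin{document}

\title[Quasilinear SPDEs in the critical dimension]{Quasilinear SPDEs in the critical dimension:\\ uniqueness and universality of the stochastic Ricci flow}
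\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quasilinear equation
\[
\partial_tu=a(u)\Delta u+\sqrt{2a(u)}\,\xi
\]
in two space dimensions, where $\xi$ is space-time white noise. The equation is scaling-critical, and we do not attenuate the noise. We assume that $a(u)\sim e^{-\gamma u}$ for large $u$, with any $0<\gamma<\sqrt{8\pi}$. We prove that the renormalized lattice approximations, started in or near equilibrium, converge to a non-Gaussian Markov process which depends on $a$ only through $\gamma$.

The limit is the stochastic Ricci flow, for which Dub\'edat and Shen constructed weak solutions. Our main step is to show that its stationary (energy) solutions are unique in law, in the whole range of $\gamma$. For the normalized flow on the torus we also obtain a spectral gap.

The proof uses no local expansion of the solution. We regularize functionals of $u$ by sampling points from the measure $e^{\gamma u}$. The law of $u$ given the sample is log-concave, and the Brascamp--Lieb and Cram\'er--Rao inequalities together show that this regularization does not increase the energy.
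\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the parabolic equation
\begin{equation}\label{spde}
\partial_tu=a(u)\Delta u+\sigma(u)\xi,\qquad \sigma=\sqrt{2a},
\end{equation}
in two space dimensions, with $\xi$ a space-time white noise. The choice of $\sigma$ makes \eqref{spde} the Langevin dynamics of the Gaussian free field with mobility $a(u)$.

Otto and Weber \cite{OW} constructed renormalized solutions of equations of this form, with general $\sigma$, for noises of parabolic regularity $\alpha-2$ with $\alpha>\frac23$. Their method and its successors rest on subcriticality, that is, on $\alpha>0$. In that regime $a(u)$ is nearly constant on small scales, so that $u$ can be described by solutions of equations with constant coefficients. White noise in two dimensions corresponds to $\alpha=0$. Then $u$ is not a function, and no scale is small enough to freeze the coefficient. We show that \eqref{spde} nevertheless has a nonlinear continuum limit.

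\medskip

We regularize on a lattice. Let $D=(0,1)^2$, let $1/\eps$ be an integer, and let $\Delta_\eps$ be the five-point Laplacian on $D_\eps:=D\cap\eps\Z^2$ with zero boundary values. With independent Brownian motions $B=(B_x)_{x\in D_\eps}$ we consider the It\^o system
\begin{equation}\label{lat}
du_\eps=\big(a_\eps(u_\eps)\Delta_\eps u_\eps+\eps^{-2}a_\eps'(u_\eps)\big)\,dt+\eps^{-1}\sqrt{2a_\eps(u_\eps)}\,dB,\qquad a_\eps:=Z_\eps a .
\end{equation}
The term $\eps^{-2}a_\eps'$ is the counterterm of \cite[Theorem 1.1]{OW}. Indeed, for this noise the constants of that theorem are $g_1=\frac12\eps^{-2}$ and $g_2=-\frac1{2a}\eps^{-2}$; the first converts Stratonovich into It\^o integration and the second contributes $\eps^{-2}a'\sigma^2/(2a)$. The factor $Z_\eps$ is a change of the unit of time. The system \eqref{lat} is reversible with respect to the discrete Gaussian free field $\mu_\eps$.

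We assume that $a$ is smooth and positive, and that for some constants $C$ and $0<\gamma'<\gamma<\sqrt{8\pi}$,
\begin{equation}\label{ass}
\lim_{v\to+\infty}e^{\gamma v}a(v)=1,\qquad \tfrac1Ce^{-\gamma'|v|}\le a(v)\le Ce^{C|v|}\quad\text{for }v\le0 .
\end{equation}
Examples are $a(v)=e^{-\gamma v}$ and $a(v)=(1+e^{\gamma v})^{-1}$. We set $Z_\eps:=c_\gamma\eps^{-\gamma^2/4\pi}$, with a constant $c_\gamma$ fixed in Lemma \ref{Lstatic}, and
\begin{equation}\label{Meps}
M_\eps:=\gamma Z_\eps^{-1}\,\eps^2\sum_{x\in D_\eps}R(u_\eps(x))\,\delta_x,\qquad R(v):=\int_0^v\frac{dw}{a(w)} .
\end{equation}
Since $\gamma R(v)\sim e^{\gamma v}$, this is a discrete version of the Gaussian multiplicative chaos $e^{\gamma u}$.

\begin{theorem}\label{T1}
Let $0<\gamma<\sqrt{8\pi}$, let $a$ satisfy \eqref{ass}, and let $u_\eps$ solve \eqref{lat}.

i) Suppose that $u_\eps(0)$ has law $\mu_\eps$. Then $M_\eps$ converges in law in $C([0,\infty);H^{-4})$, jointly with the finite-dimensional distributions of $u_\eps$, to a limit $(M_t,u_t)_{t\ge0}$. At each time $u_t$ is a Gaussian free field and $M_t$ is its chaos $e^{\gamma u_t}$. The limit is a reversible and ergodic Markov process which depends on $a$ only through $\gamma$. The process $(u_t)_{t\geq0}$ is not Gaussian.

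ii) Suppose that $u_\eps(0)$ has law $\rho_\eps\mu_\eps$ with uniformly integrable densities $\rho_\eps$, and that $M_\eps(0)$ converges in law. Then the same convergence holds, and the limit is the same Markov process started from the limiting law.
\end{theorem}

Part ii) applies when the relative entropies with respect to $\mu_\eps$ are bounded. After a rescaling of $u$ the parameter $\gamma$ becomes the strength of the noise. It need not be small and does not depend on $\eps$. The value $\sqrt{8\pi}$ is the threshold at which the chaos degenerates.

\medskip

The limit solves
\begin{equation}\label{srf}
\partial_tM=\gamma\Delta u+\gamma\sqrt{2M}\,\xi,\qquad M=e^{\gamma u}.
\end{equation}
With $2\phi=\gamma u$, this is the evolution of the area form of the metric $e^{2\phi}|dx|^2$ under the \emph{stochastic Ricci flow} $\partial_t\phi=e^{-2\phi}\Delta\phi+\frac{\gamma}{\sqrt2}e^{-\phi}\xi$. Dub\'edat and Shen \cite{DS} introduced this flow and constructed weak solutions on the torus by Dirichlet forms, for the same range of $\gamma$. Their construction gives neither uniqueness nor the convergence of a regularization.

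We call a solution of the martingale problem for \eqref{srf} \emph{stationary} if its one-time marginals are those of the free field and its time reversal solves the same martingale problem, see Definition \ref{Dsol}. No Markov property is assumed. On the torus we factor out the total area, which is an autonomous one-dimensional diffusion.

\begin{theorem}\label{T2}
Let $0<\gamma<\sqrt{8\pi}$. On the square, and on the torus with unit total area, the stochastic Ricci flow has a stationary solution, and this solution is unique in law. It is an ergodic Markov process. On the torus its generator has a spectral gap.
\end{theorem}

Both theorems concern initial laws which are absolutely continuous with respect to the free field. We do not treat arbitrary deterministic initial data or pathwise uniqueness.

\medskip

Let us describe the argument. The energy of a functional $F$ under \eqref{srf} is, up to a constant, $\E\int|\delta F/\delta M|^2\,dM$. Uniqueness will follow once every functional of finite energy can be approximated, with bounded energy, by smooth functions of finitely many integrals $\int f\,dM$. For semilinear equations one does this by conditioning on finitely many Gaussian modes. That is impossible here, because every nonzero linear functional of $u$ has infinite energy (Corollary \ref{Cprop}).

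Instead we sample a Poisson process $\Pi_t$ with intensity $tM$ and replace $F$ by
\[
F^t:=\E\big[\,\E[F\,|\,\Pi_t]\,\big|\,u\big].
\]
The likelihood of a sample $\{x_i\}$ is formally $\exp(\gamma\sum_iu(x_i)-t\int e^{\gamma u})$. Its logarithm is concave in $u$, with Hessian $-t\gamma^2M$, and $M$ is exactly the metric which defines the energy. The Brascamp--Lieb inequality therefore bounds the error $F-\E[F|\Pi_t]$ by the energy of $F$. The Cram\'er--Rao inequality bounds the energy of $F^t$ by the same error. The two constants cancel. The resolution of the sample adapts itself to $M$, which is why no smallness of $\gamma$ is needed.

\medskip

We finish with related work. Soon after \cite{OW}, paracontrolled approaches to quasilinear equations appeared in \cite{FG,BDH}. Rougher noises, including white noise in one dimension, were treated in \cite{GH,Ge}, and \cite{OSSW,LOTT,BHK} address the whole subcritical range. For critical semilinear equations, Gaussian large-scale limits are known for logarithmically attenuated noise \cite{DG} and, for equations of Burgers type, at fixed coupling \cite{CMT,CKM}. The critical stochastic heat flow \cite{CSZ} is a non-Gaussian limit for a linear equation. The dynamical Liouville equation \cite{Ga} involves the same chaos as \eqref{srf} but is semilinear. We know of no earlier convergence theorem with a non-Gaussian limit for a critical quasilinear SPDE.

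Several ingredients come from elsewhere. Our notion of solution follows the energy solutions of \cite{GJ,GuJ}, whose uniqueness for the KPZ equation was proved in \cite{GP}. Lemma \ref{Lfb} is the forward-backward decomposition of Lyons and Zheng \cite{LZ}. The link between uniqueness and the equality of two Sobolev spaces is classical for symmetric Markov semigroups, see \cite{Eb}. The pair of conditional expectations defining $F^t$ appears, for log-concave measures on $\R^n$, in \cite{KP} with Gaussian observations and in \cite{GLLST} with exponential families. Log-concavity of the posterior is familiar for log-Gaussian Cox processes \cite{MSW}. What is new here is the use of this pair as a mollifier for a singular SPDE.

\section{Setup}

We treat two geometries at once.
\begin{itemize}
\item[(S)] $D=(0,1)^2$ with zero boundary values, and $\cD:=C_c^\infty(D)$.
\item[(T)] $D=\R^2/\Z^2$ and $\cD:=C^\infty(D)$. Fields are taken modulo constants and represented with mean zero.
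\end{itemize}
Fix a basis $e_j\in\cD$, $j\geq 1$, of the corresponding space $H^1_0$, orthonormal for $(f,h)_\nabla:=\int\nabla f\cdot\nabla h$. The Gaussian free field is $u=\sum_jz_je_j$ with independent standard Gaussians $z_j=-u(\Delta e_j)$. We denote its law by $\mu$ and its circle averages by $u^\delta$. We use the following known facts for $0<\gamma<\sqrt{8\pi}$.
\begin{itemize}
\item[(F1)] The measures $\delta^{\gamma^2/4\pi}e^{\gamma u^\delta}dx$ converge vaguely, almost surely along dyadic $\delta\downarrow0$, to a finite nonzero measure $M^0$ without atoms. The measure $\E M^0$ has a bounded density. See \cite{DuS,BP}.
\item[(F2)] Almost surely $M^0$ is carried by the thick points, that is, the points $x$ with $u^\delta(x)/\log\frac1\delta\to\frac\gamma{2\pi}$. A fixed point is almost surely not thick. See \cite{BP}.
\item[(F3)] The field $u$ is almost surely a measurable function of $M^0$. In case (T) it is a function of $M^0/M^0(D)$. See \cite[Theorem 1.1]{BSS}, which on the torus is applied in discs.
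\end{itemize}
The set of $u$ for which the limit in (F1) exists is invariant under adding $h\in\cD$, and on this set
\begin{equation}\label{shift}
M^0[u+h]=e^{\gamma h}M^0[u].
\end{equation}

We write $M(f):=\int f\,dM$ and define
\begin{align*}
M&:=M^0, &(f,h)_M&:=M(fh)&&\text{in case (S)},\\
M&:=M^0/M^0(D), &(f,h)_M&:=M(fh)-M(f)M(h)&&\text{in case (T)}.
\end{align*}
By (F3) we may identify functions of $u$ with functions of $M$, and we also write $\mu$ for the law of $M$. Let $\partial_h$ denote the derivative along $s\mapsto u+sh$. In both cases \eqref{shift} gives
\begin{equation}\label{dM}
\partial_hM(f)=\gamma(f,h)_M .
\end{equation}
Gaussian integration by parts reads $\E[\partial_hF]=-\E[F\,u(\Delta h)]$.

We need the Cameron--Martin formula for the chaos in the following standard form. For $x=(x_1,\dots,x_k)\in D^k$ let $\mu_x$ be the law under which the $z_j$ are independent Gaussians with variance one and means $\gamma\sum_ie_j(x_i)$.

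\begin{lemma}\label{Lpalm}
For every $k$ there is a function $m_k\colon D^k\to[0,\infty)$ such that
\[
\mu(du)\,(M^0)^{\otimes k}(dx)=m_k(x)\,dx\;\mu_x(du).
\]
\end{lemma}

Finally, in case (S) let $f_k(x):=\sin(\pi k_1x_1)\sin(\pi k_2x_2)$ for $k_1,k_2\geq1$. The space $H^{-4}$ in Theorem \ref{T1} has the norm $(\sum_k|k|^{-8}M(f_k)^2)^{1/2}$.

\section{Analysis of the limit equation}\label{s:limit}

\begin{definition}\label{Dsol}
Let $(M_t)_{t\ge0}$ be a vaguely continuous process of nonnegative measures on $D$, adapted to a filtration $(\cF_t)$, and let $u_t$ be the field determined by $M_t$. We call it a stationary solution if the following hold.
\begin{itemize}
\item[i)] For every $t$ the law of $M_t$ is $\mu$.
\item[ii)] For every $f\in\cD$ the process
\[
N^f_t:=M_t(f)-M_0(f)-\gamma\int_0^tu_s(\Delta f)\,ds
\]
is a martingale with quadratic variation $2\gamma^2\int_0^t(f,f)_{M_s}ds$.
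\item[iii)] For every $T$ the process $(M_{T-t})_{t\le T}$ satisfies ii) in its own filtration.
\end{itemize}
\end{definition}

In case (S), property ii) is the weak form of \eqref{srf}. In case (T), It\^o's formula shows that it is what one obtains from \eqref{srf} on dividing by the total area and changing time by the inverse of that area.

\medskip

We now introduce two Sobolev spaces. Let $\cC$ be the linear span of the functions
\begin{equation}\label{cyl}
F=\Phi(M(f_1),\dots,M(f_k)),\qquad \Phi\in C_c^\infty(\R^k),\quad 0\le f_i\in\cD .
\end{equation}
This is an algebra of bounded functions. By \eqref{shift} it is invariant under the shifts $u\mapsto u+h$, $h\in\cD$. By (F3) it generates all events up to null sets, so it is dense in $L^2(\mu)$. For $F\in\cC$ the derivative $\partial_hF$ is bounded, because $|(f_i,h)_M|\le2\|h\|_\infty M(f_i)$.

Let $\cH$ be the Hilbert space of vector fields $b=b(u,x)$ with norm
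\[
\|b\|^2:=\E(b,b)_M .
\]
In case (T) we identify vector fields which differ by a function of $u$ alone. The span $\cV$ of the products $Gh$, with $G\in\cC$ and $h\in\cD$, is dense in $\cH$. For $F$ as in \eqref{cyl} we set
\begin{equation}\label{grad}
\nabla F:=\gamma\sum_i\partial_i\Phi\,f_i\in\cV,\qquad\dv(Gh):=\partial_hG+G\,u(\Delta h)\in L^2(\mu).
\end{equation}
By \eqref{dM} we have $\partial_hF=(\nabla F,h)_M$. Gaussian integration by parts therefore gives
\begin{equation}\label{ibp}
\E[F\dv b]=-\E(\nabla F,b)_M\qquad\text{for all }b\in\cV .
\end{equation}
Since $\cC$ and $\cV$ are dense, \eqref{ibp} also shows that $\nabla$ and $\dv$ are well-defined linear maps.

\begin{definition}
The space $W$ consists of all $F\in L^2(\mu)$ for which \eqref{ibp} holds with some $\nabla F\in\cH$. It is a Hilbert space with norm $(\E F^2+\|\nabla F\|^2)^{1/2}$. The space $W_0$ is the closure of $\cC$ in $W$.
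\end{definition}

The Dirichlet form construction of \cite{DS} works with a space of the type $W_0$. Other solutions could exist if $W$ were larger. The first lemma collects elementary properties of the two spaces.

\begin{lemma}\label{Lbasic}
i) Let the $f_i$ be bounded nonnegative Borel functions, and let $\Phi\in C^1(\R^k)$ be bounded with bounded gradient. Then $F=\Phi(M(f_1),\dots,M(f_k))$ belongs to $W_0$, and $\nabla F$ is given by \eqref{grad}.

ii) Let $F\in W$ and $n\ge1$. For almost every $(z_j)_{j>n}$, the function $(z_1,\dots,z_n)\mapsto F$ belongs to $W^{1,2}_{\rm loc}(\R^n)$, with $\partial F/\partial z_j=(\nabla F,e_j)_M$.
\end{lemma}

\medskip

We now introduce the sample $\Pi_t$. In case (S) it is, given $u$, a Poisson process with intensity $tM$. In case (T) we take $t$ to be an integer, and $\Pi_t$ consists of $t$ independent points with law $M$. We write $\Pi_t(h)$ for the sum of $h$ over the sample. In both cases
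\begin{equation}\label{fisher}
\Var\big(\Pi_t(h)\,\big|\,u\big)=t\,(h,h)_M .
\end{equation}
The next two lemmas are the core of the paper. The first is a Poincar\'e inequality at the resolution of the sample.

\begin{lemma}\label{Lpoinc}
For every $F\in W$,
\begin{equation}\label{poinc}
\E\big(F-\E[F\,|\,\Pi_t]\big)^2\le\frac1{t\gamma^2}\,\|\nabla F\|^2 .
\end{equation}
\end{lemma}

The second is a reverse inequality with the reciprocal constant. Note that its conclusion involves the smaller space $W_0$.

\begin{lemma}\label{Lcr}
Let $K$ be a square-integrable function of $\Pi_t$ and let $\hat K:=\E[K\,|\,u]$. Then $\hat K\in W_0$ and
\begin{equation}\label{cr}
\|\nabla\hat K\|^2\le t\gamma^2\,\E(K-\hat K)^2 .
\end{equation}
\end{lemma}

Together they give the main analytic result.

\begin{proposition}\label{PHW}
For $F\in W$, the function $F^t:=\E[\,\E[F|\Pi_t]\,|\,u]$ belongs to $W_0$ and satisfies
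\[
\|\nabla F^t\|\le\|\nabla F\|,\qquad\E(F^t-F)^2\le\frac1{t\gamma^2}\|\nabla F\|^2 .
\]
Consequently $W_0=W$.
\end{proposition}

\medskip

To pass from Proposition \ref{PHW} to uniqueness we need one estimate on solutions. It is the only place where time reversal is used.

\begin{lemma}\label{Lfb}
Every stationary solution satisfies, for $b\in\cV$ and $s<t$,
\[
\E\Big(\int_s^t(\dv b)(M_r)\,dr\Big)^2\le2(t-s)\|b\|^2 .
\]
\end{lemma}

The operator $\nabla\colon W\to\cH$ is closed and densely defined in $L^2(\mu)$. Hence $L:=-\nabla^*\nabla$ is self-adjoint and nonpositive. For $F\in\cC$ we have $LF=\dv\nabla F$, which for \eqref{cyl} reads
\begin{equation}\label{gen}
LF=\gamma\sum_i\partial_i\Phi\;u(\Delta f_i)+\gamma^2\sum_{i,j}\partial_i\partial_j\Phi\;(f_i,f_j)_M .
\end{equation}

\begin{proposition}\label{Puniq}
Every stationary solution satisfies
\[
\E[F(M_t)\,|\,\cF_s]=(e^{(t-s)L}F)(M_s)\qquad\text{for }F\in L^2(\mu)\text{ and }s<t .
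\]
In particular, it is a Markov process and its law is unique.
\end{proposition}

The remaining assertions of the theorems come from the following properties of $L$.

\begin{corollary}\label{Cprop}
i) The kernel of $L$ consists of the constants.

ii) In case (T) there is $c>0$ such that $c\Var F\le\|\nabla F\|^2$ for all $F\in W$.

iii) No nonzero functional $F=\sum_jk_jz_j$ with $\sum_jk_j^2<\infty$ belongs to $W$. The field $(u_t)_{t\geq0}$ of a stationary solution is not a Gaussian process.
\end{corollary}

\section{Lattice approximation}\label{s:lattice}

In this section we work in case (S) and assume \eqref{ass}. The discrete free field is
\[
\mu_\eps(du)\propto e^{-E_\eps(u)}\,du,\qquad E_\eps(u):=-\frac{\eps^2}2\sum_{x\in D_\eps}u(x)\Delta_\eps u(x).
\]
We write $u_\eps(f):=\eps^2\sum_xu_\eps(x)f(x)$. Besides $M_\eps$ we need the positive measure
\[
\tilde M_\eps:=Z_\eps^{-1}\eps^2\sum_{x\in D_\eps}\frac{\delta_x}{a(u_\eps(x))} .
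\]
The first lemma shows that the counterterm in \eqref{lat} disappears from the equation for $M_\eps$.

\begin{lemma}\label{Ldyn}
Started from $\mu_\eps$, the solution of \eqref{lat} does not explode and is reversible. For every continuous $f$ vanishing on $\partial D$,
\begin{equation}\label{latmart}
N^f_\eps(t):=M_\eps(t)(f)-M_\eps(0)(f)-\gamma\int_0^tu_\eps(s)(\Delta_\eps f)\,ds
\end{equation}
is a continuous martingale with quadratic variation $2\gamma^2\int_0^t\tilde M_\eps(s)(f^2)\,ds$.
\end{lemma}

The second lemma concerns a fixed time. For $a(v)=e^{-\gamma v}$ it is known.

\begin{lemma}\label{Lstatic}
There are a constant $c_\gamma>0$, independent of $a$, and a coupling of $u_\eps\sim\mu_\eps$ with $u\sim\mu$ such that, in $L^1$ as $\eps\downarrow0$,
\begin{align*}
u_\eps(f)&\to u(f),& u_\eps(\Delta_\eps f)&\to u(\Delta f)&&\text{for }f\in\cD,\\
M_\eps(f)&\to M(f),&\tilde M_\eps(f)&\to M(f)&&\text{for }f\in C(\bar D).
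\end{align*}
Moreover $\E\|M_\eps-M\|_{H^{-4}}\to0$, and $\E\,u_\eps(f)^2\le C\|f\|_\infty^2$ uniformly in $\eps$ and $f$.
\end{lemma}

In the next statement, the random variable $\Theta_\eps$ will later be the density of the initial law.

\begin{proposition}\label{Ptight}
Let $u_\eps$ solve \eqref{lat} with $u_\eps(0)\sim\mu_\eps$, and let $\Theta_\eps$ be a tight family of real-valued functions of $u_\eps(0)$. Then $(\Theta_\eps,M_\eps)$ is tight in $\R\times C([0,\infty);H^{-4})$. Every subsequential limit $(\Theta,M)$ is a stationary solution in the filtration generated by $\Theta$ and $M$. Along the subsequence, the finite-dimensional distributions of $u_\eps$ converge jointly to those of $u$.
\end{proposition}

\section{Proofs for the limit equation}

\subsection{Proof of Lemma \ref{Lpalm}}
Since $M^0$ has no atoms, the diagonals of $D^k$ carry no mass. It therefore suffices to consider $x$ in a product of $k$ open discs with disjoint closures in $D$. For small $\delta$ the covariances of $u^\delta$ between different discs are bounded. By Fatou's lemma, $\E(M^0)^{\otimes k}(O)\le C|O|$ for every open subset $O$ of the product. So the measure on the left-hand side is finite there, and its $x$-marginal has a density $m_k$.

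By \eqref{shift}, we have $M^0[u]=\exp(\gamma\sum_{j\le n}z_je_j)\,M^0[\sum_{j>n}z_je_j]$. Hence, given $x$ and $(z_j)_{j>n}$, the vector $(z_1,\dots,z_n)$ has density proportional to
\[
\exp\Big(\sum_{j\le n}\Big(-\frac12z_j^2+\gamma z_j\sum_ie_j(x_i)\Big)\Big).
\]
This does not depend on $(z_j)_{j>n}$, so it is also the density given $x$ alone. As $n$ is arbitrary, the conditional law of $u$ given $x$ is $\mu_x$. \qed

\subsection{Proof of Lemma \ref{Lbasic}}

\step{1} Proof of i). Choose uniformly bounded functions $0\le f_i^n\in\cD$ which converge to $f_i$ in $L^2(\E M)$. Then $M(f_i^n)\to M(f_i)$ in probability. Choose $\Phi^n\in C_c^\infty$ such that $\Phi^n\to\Phi$ and $\nabla\Phi^n\to\nabla\Phi$, boundedly and locally uniformly. The resulting elements of $\cC$ converge to $F$ in $L^2(\mu)$. Their gradients converge in $\cH$ to the expression in \eqref{grad}, by bounded convergence for the finite measure $\mu(du)M(dx)$.

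\step{2} Extension of the class of test functions. Let $F\in W$ and $h\in\cD$, and set
\[
\eta:=(\nabla F,h)_M+F\,u(\Delta h)\in L^1(\mu).
\]
With $b=Gh$, identity \eqref{ibp} reads $\E[F\partial_hG]=-\E[G\eta]$ for $G\in\cC$. We apply this to $G_r:=G(\cdot+rh)\in\cC$ and integrate in $r$:
\begin{equation}\label{flow}
\E[F(G_s-G)]=-\int_0^s\E[G_r\,\eta]\,dr .
\end{equation}
Both sides are continuous under bounded pointwise convergence of $G$. They do not change if $G$ is modified on a null set, because shifts by $h$ preserve null sets. By the monotone class theorem and (F3), \eqref{flow} holds for every bounded measurable $G$.

\step{3} Proof of ii). Take $h=e_j$ with $j\le n$, and $G=\zeta(z_1,\dots,z_n)G'$, where $\zeta\in C_c^\infty(\R^n)$ and $G'$ is a bounded function of $(z_i)_{i>n}$. Differentiating \eqref{flow} at $s=0$ gives
\[
\E[F\,\partial_j\zeta\,G']=-\E\big[\zeta\,G'\big((\nabla F,e_j)_M-z_jF\big)\big].
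\]
We let $G'$ vary and use a countable dense family of $\zeta$. This shows that, for almost every $(z_i)_{i>n}$, the weak derivative of $F$ in $z_j$ is $(\nabla F,e_j)_M$. Its square is at most $(\nabla F,\nabla F)_M(e_j,e_j)_M$. For almost every $(z_i)_{i>n}$ the first factor is locally integrable in $(z_1,\dots,z_n)$, and the second is continuous by \eqref{shift}. \qed

\subsection{Proof of Lemma \ref{Lpoinc}}

\step{1} The conditional law. Set $U:=tM^0(D)$ in case (S) and $U:=t\log M^0(D)$ in case (T). List the points of $\Pi_t$ in random order as $x\in D^k$. On the event that there are $k$ points, the joint law of $(u,x)$ is a constant multiple of $e^{-U(u)}\mu(du)(M^0)^{\otimes k}(dx)$. By Lemma \ref{Lpalm}, the conditional law of $u$ given $x$ is
\[
P_x(du)\propto e^{-U(u)}\mu_x(du).
\]
We write $\E_x$ and $\Var_x$ for expectation and variance under $P_x$.

The average of $P_x$ over the sample is $\mu$. So a given $\mu$-null set is $P_x$-null for almost every $x$. In particular, for almost every $x$, the conclusions of Lemma \ref{Lbasic} ii) and \eqref{shift} hold $P_x$-almost surely for all $n$, and $\E_x[F^2+(\nabla F,\nabla F)_M]<\infty$. We fix such an $x$.

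\step{2} Finitely many coordinates. Let $\mathcal T_n:=\sigma(z_j:j>n)$. We claim
\begin{equation}\label{findim}
\Var_x(F\,|\,\mathcal T_n)\le\frac1{t\gamma^2}\,\E_x\big[(\nabla F,\nabla F)_M\,\big|\,\mathcal T_n\big].
\end{equation}
Given $\mathcal T_n$, the vector $z=(z_1,\dots,z_n)$ has density proportional to $e^{-V}$, where
\[
V(z)=\frac12|z|^2-\gamma\sum_{j\le n}z_j\sum_ie_j(x_i)+U .
\]
By \eqref{shift}, $V$ is smooth. For $y\in\R^n$ and $h_y:=\sum_jy_je_j$ we find in both cases
\begin{equation}\label{hess}
y\cdot V''(z)y=|y|^2+t\gamma^2(h_y,h_y)_M .
\end{equation}

The Brascamp--Lieb inequality \cite[Theorem 4.1]{BL} states that, under a probability density proportional to $e^{-V}$ with $V''>0$, the variance of $F$ is at most the expectation of $\partial_zF\cdot(V'')^{-1}\partial_zF$. Since $V''\ge1$, it extends from smooth functions to square-integrable $F\in W^{1,2}_{\rm loc}$ by cut-off and mollification. By Lemma \ref{Lbasic} ii) and \eqref{hess},
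\begin{align*}
\partial_zF\cdot(V'')^{-1}\partial_zF&=\sup_y\big(2y\cdot\partial_zF-y\cdot V''y\big)\\
&\le\sup_y\big(2(\nabla F,h_y)_M-t\gamma^2(h_y,h_y)_M\big)\le\frac{(\nabla F,\nabla F)_M}{t\gamma^2}.
\end{align*}
This proves \eqref{findim}.

\step{3} Conclusion. The measure $P_x$ is absolutely continuous with respect to the product measure $\mu_x$. By Kolmogorov's zero-one law, $\bigcap_n\mathcal T_n$ is trivial under $P_x$. By the reverse martingale theorem, $\E_x[F|\mathcal T_n]\to\E_xF$ in $L^2(P_x)$. Therefore
\[
\Var_xF=\lim_{n\to\infty}\E_x\Var_x(F\,|\,\mathcal T_n)\overset{\eqref{findim}}{\le}\frac1{t\gamma^2}\,\E_x(\nabla F,\nabla F)_M .
\]
Averaging over $x$ gives \eqref{poinc}. \qed

\subsection{Proof of Lemma \ref{Lcr}}

\step{1} Functions of finitely many counts. Let $A_1,\dots,A_k$ be a Borel partition of $D$. Let $K$ be a finitely supported function of the numbers of sample points in the $A_i$. Then $\hat K=\Phi(M(A_1),\dots,M(A_k))$. In case (S), $\Phi(m)$ is a polynomial times $e^{-t\sum_im_i}$, and in case (T) it is a polynomial. On the range of its arguments, $\Phi$ agrees with a bounded $C^1$ function with bounded gradient. By Lemma \ref{Lbasic} i), $\hat K\in W_0$, and $\nabla\hat K$ is constant on each $A_i$.

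Fix $u$, and let $h$ be constant on each $A_i$. Replace $M$ by $e^{\gamma sh}M$, normalized in case (T). This multiplies the law of the sample by $e^{\gamma s\Pi_t(h)}/\E[e^{\gamma s\Pi_t(h)}|u]$. Differentiating $\hat K$ at $s=0$ gives
\[
(\nabla\hat K,h)_M=\gamma\Cov\big(K,\Pi_t(h)\,\big|\,u\big).
\]
By the Cauchy--Schwarz inequality and \eqref{fisher},
\[
(\nabla\hat K,h)_M^2\le t\gamma^2\Var(K\,|\,u)\,(h,h)_M .
\]
We choose $h=\nabla\hat K$, divide by $(h,h)_M$ where it is nonzero, and take the expectation. This gives \eqref{cr}.

\step{2} Approximation. The functions $K$ of Step 1 form a vector space, as one sees by passing to a common refinement of two partitions. This space is dense among the square-integrable functions of $\Pi_t$. By Step 1, the linear map $K\mapsto\hat K$ is bounded from it into the closed space $W_0$. So the conclusion extends to all $K$. \qed

\subsection{Proof of Proposition \ref{PHW}}
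Let $K:=\E[F|\Pi_t]$, so that $F^t=\hat K$. Since $\hat K$ is the orthogonal projection of $K$ onto the functions of $u$, and $F$ is such a function,
\[
\E(K-\hat K)^2+\E(\hat K-F)^2=\E(K-F)^2\overset{\eqref{poinc}}{\le}\frac1{t\gamma^2}\|\nabla F\|^2 .
\]
Together with Lemma \ref{Lcr}, this gives $F^t\in W_0$ and both estimates. They imply that $F^t\to F$ weakly in $W$ as $t\to\infty$. The closed subspace $W_0$ is weakly closed, so $F\in W_0$. \qed

\subsection{Proof of Lemma \ref{Lfb}}
First let $b=Gh$. The processes $G_r:=G(M_r)$ and $Y_r:=\gamma^{-1}M_r(h)$ are continuous semimartingales. By polarization in Definition \ref{Dsol} ii) and by \eqref{dM}, their covariation has derivative $2(\partial_hG)(M_r)$. Along partitions of $[s,t]$ with vanishing mesh we therefore have, in probability,
\begin{equation}\label{strat}
\sum_j\tfrac12(G_{r_j}+G_{r_{j+1}})(Y_{r_{j+1}}-Y_{r_j})\;\longrightarrow\;\int_s^t(\dv b)(M_r)\,dr+I(b),
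\end{equation}
where $I(b):=\gamma^{-1}\int_s^tG_r\,dN^h_r$.

By Definition \ref{Dsol} iii), the same holds for the reversed process, with a stochastic integral $\hat I(b)$. Under time reversal the left-hand side of \eqref{strat} changes sign, while the time integral on the right does not. Adding the two identities gives
\[
2\int_s^t(\dv b)(M_r)\,dr=-I(b)-\hat I(b).
\]
This extends to finite sums, that is, to all $b\in\cV$. By It\^o's isometry and Definition \ref{Dsol} i), both $I(b)$ and $\hat I(b)$ have second moment $2(t-s)\|b\|^2$. \qed

\subsection{Proof of Proposition \ref{Puniq}}
Fix $s$ and a bounded $\cF_s$-measurable random variable $\Theta$.

\step{1} Extension of the martingale problem. We claim that for all $F$ in the domain of $L$ and all $t>s$,
\begin{equation}\label{mp}
\E\Big[\Theta\Big(F(M_t)-F(M_s)-\int_s^t(LF)(M_r)\,dr\Big)\Big]=0 .
\end{equation}
For $F\in\cC$ this is It\^o's formula together with \eqref{gen}.

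For general $F$ we use two approximations. By the definition of $W$, the operator $-\nabla$ is the adjoint of $\dv\colon\cV\to L^2(\mu)$. Hence $-\nabla^*$ is the closure of $\dv$. Since $\nabla F$ lies in the domain of $\nabla^*$, there are $b_n\in\cV$ with
\[
\|b_n-\nabla F\|\to0,\qquad\dv b_n\to LF\quad\text{in }L^2(\mu).
\]
By Proposition \ref{PHW}, there are also $F_n\in\cC$ with $F_n\to F$ in $W$. Then $\nabla F_n-b_n$ belongs to $\cV$ and tends to zero in $\cH$. We write
\[
\int_s^t(LF_n)(M_r)\,dr=\int_s^t\big(\dv(\nabla F_n-b_n)\big)(M_r)\,dr+\int_s^t(\dv b_n)(M_r)\,dr .
\]
The first integral on the right tends to zero in $L^2$ by Lemma \ref{Lfb}. The second tends to $\int_s^t(LF)(M_r)dr$ in $L^2$, because each $M_r$ has law $\mu$. So \eqref{mp} passes from $F_n$ to $F$.

\step{2} Conclusion. For $t\ge s$ define $\rho_t\in L^\infty(\mu)$ by $\E[\Theta F(M_t)]=\int\rho_tF\,d\mu$. Let $Q_\Lambda$ be the spectral projection of $-L$ onto $[0,\Lambda]$. By \eqref{mp}, the function $t\mapsto Q_\Lambda\rho_t$ solves the linear differential equation with the bounded generator $LQ_\Lambda$. Hence $Q_\Lambda\rho_t=e^{(t-s)L}Q_\Lambda\rho_s$. Letting $\Lambda\to\infty$ gives $\rho_t=e^{(t-s)L}\rho_s$, that is,
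\[
\E[\Theta F(M_t)]=\E\big[\Theta\,(e^{(t-s)L}F)(M_s)\big].
\]
This is the claimed identity. Together with Definition \ref{Dsol} i), it determines all finite-dimensional distributions. \qed

\subsection{Proof of Corollary \ref{Cprop}}

\step{1} Proof of i). If $LF=0$, then $\nabla F=0$. By Lemma \ref{Lbasic} ii), $F$ is measurable with respect to $(z_j)_{j>n}$ for every $n$, and hence constant. Conversely, constants have zero gradient by Lemma \ref{Lbasic} i).

\step{2} Proof of ii). Take $t=1$, so that the sample is a single point $x$. By translation invariance it is uniformly distributed. Let $\E F=0$ and $K(x):=\E[F|x]$, so that $\int K\,dx=0$.

By Lemma \ref{Lpalm} and translation invariance, $\E[M\otimes M]=p(x-y)\,dx\,dy$ for a probability density $p$. Its Fourier coefficients at nonzero frequencies have modulus less than one and tend to zero. So their supremum $\theta$ is less than one, and $\E\,M(K)^2\le\theta\,\E K^2$. Therefore
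\[
\E K^2=\E[F\,M(K)]\le(\E F^2)^{1/2}(\theta\,\E K^2)^{1/2},
\]
that is, $\E K^2\le\theta\,\E F^2$. By \eqref{poinc},
\[
(1-\theta)\,\E F^2\le\E F^2-\E K^2=\E(F-K)^2\le\gamma^{-2}\|\nabla F\|^2 .
\]

\step{3} Proof of iii). Suppose that $F=\sum_jk_jz_j\in W$, and set $k:=\sum_jk_je_j$. Gaussian integration by parts gives $\E[F\dv(Gh)]=-(k,h)_\nabla\,\E G$. Comparing with \eqref{ibp}, we obtain $(\nabla F,h)_M=(k,h)_\nabla$ almost surely, for each $h\in\cD$. Thus the deterministic distribution $\Delta k$ is a finite signed measure which is almost surely absolutely continuous with respect to $M$. By (F2) it is almost surely carried by the thick points. By (F2) and Fubini's theorem, the thick points almost surely have $|\Delta k|$-measure zero. Hence $k=0$.

If $(u_t)$ were Gaussian, then $(e^{L}z_1)(u_0)=\E[z_1(u_1)|u_0]$ would be a linear functional of $u_0$. It lies in the domain of $L$, hence in $W$, so it would vanish. This contradicts the injectivity of $e^{L}$. \qed

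\section{Proofs for the lattice approximation}

\subsection{Proof of Lemma \ref{Ldyn}}
The generator of \eqref{lat} is
\[
F\mapsto\eps^{-2}e^{E_\eps}\sum_x\frac{\partial}{\partial u(x)}\Big(e^{-E_\eps}a_\eps(u(x))\frac{\partial F}{\partial u(x)}\Big).
\]
It has smooth coefficients, is locally uniformly elliptic, and is symmetric with respect to $\mu_\eps$. Let $\chi$ be a smooth cut-off equal to one near the origin. By \eqref{ass}, $a(u(x))$ is $\mu_\eps$-integrable, so the Dirichlet energy of $\chi(u/\Lambda)$ is $O(\Lambda^{-2})$. By the recurrence criterion \cite[Theorem 1.6.3]{FOT}, the diffusion is recurrent and hence does not explode. It is therefore reversible.

Since $R'=1/a$ and $R''=-a'/a^2$, It\^o's formula gives
\[
Z_\eps^{-1}\,dR(u_\eps)=\Delta_\eps u_\eps\,dt+\eps^{-1}\sqrt{2/a_\eps(u_\eps)}\,dB .
\]
Here the It\^o correction has cancelled the counterterm. Summation by parts yields \eqref{latmart} and the quadratic variation. The latter is integrable by \eqref{ass}. \qed

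\subsection{Proof of Lemma \ref{Lstatic}}

\step{1} The coupling. Cut each lattice square along a diagonal. Let $V_\eps\subset H^1_0(D)$ be the space of continuous functions which are affine on each triangle. On $V_\eps$ we have $\frac12\int|\nabla v|^2=E_\eps(v)$. So the nodal values $u_\eps$ of the orthogonal projection of $u$ onto $V_\eps$ have law $\mu_\eps$.

Regard lattice functions as step functions, constant on the squares of side $\eps$ centred at the lattice points. Then $u_\eps=T_\eps u$, where $T_\eps\colon H_0^1\to L^2$ is the projection followed by passage to the step function. The projections converge strongly to the identity, the inclusion $H^1_0\to L^2$ is compact, and the passage to step functions changes $v\in V_\eps$ by at most $C\eps\|\nabla v\|_{L^2}$. Hence $T_\eps$ converges in operator norm to the inclusion. This proves all assertions on the linear functionals of $u_\eps$.

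\step{2} The exponential. Let $G_\eps$ be the covariance of the step function $u_\eps$, and let $\mathrm{CR}$ be the conformal radius of $D$. We use three standard estimates \cite[Lecture 1]{Bi}. The kernel $G_\eps$ converges off the diagonal to the Green function of $-\Delta$. Moreover, with a lattice constant $c_0$,
\begin{align*}
G_\eps(x,y)&\le\frac1{2\pi}\log\frac1{|x-y|+\eps}+C,\\
G_\eps(x,x)-\frac1{2\pi}\log\frac1\eps&\to c_0+\frac1{2\pi}\log\mathrm{CR}(x)\qquad\text{for }x\in D .
\end{align*}
Consider the measures $\exp(\gamma u_\eps(x)-\frac{\gamma^2}2G_\eps(x,x))\,dx$. By the upper bound and Kahane's convexity inequality, their total masses are bounded in $L^p$ for $1<p<8\pi/\gamma^2$, see \cite{BP}.

We now apply Shamov's approximation theorem \cite[Theorem 25]{Sha}. Its hypotheses are that the total masses are uniformly integrable, that $T_\eps h\to h$ in measure for every $h\in H^1_0$, and that the covariance kernels converge in measure. Its conclusion is that the measures, tested against any bounded function, converge in $L^1$ to the chaos of $u$ with expectation $dx$. This chaos is $\mathrm{CR}^{-\gamma^2/4\pi}M$.

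Set $c_\gamma:=e^{\gamma^2c_0/2}$. Then $Z_\eps^{-1}\exp(\frac{\gamma^2}2G_\eps(x,x))$ is bounded and converges pointwise to $\mathrm{CR}(x)^{\gamma^2/4\pi}$. We conclude that
\begin{equation}\label{gmc}
Z_\eps^{-1}\eps^2\sum_xf(x)e^{\gamma u_\eps(x)}\to M(f)\quad\text{in }L^1,\qquad f\in C(\bar D).
\end{equation}

\step{3} General $a$. By \eqref{ass}, for every $\delta>0$ there is $C_\delta$ such that
\[
\Big|\frac1{a(v)}-e^{\gamma v}\Big|+\big|\gamma R(v)-e^{\gamma v}\big|\le\delta e^{\gamma v}+C_\delta e^{\gamma'|v|}\qquad\text{for all }v\in\R .
\]
The bound on $G_\eps(x,x)$ gives
\[
Z_\eps^{-1}\E e^{\gamma u_\eps(x)}\le C,\qquad Z_\eps^{-1}\E e^{\gamma'|u_\eps(x)|}\le C\eps^{(\gamma^2-\gamma'^2)/4\pi}.
\]
So $M_\eps$ and $\tilde M_\eps$ differ from the measure in \eqref{gmc} by terms whose expected total variation tends to zero. Finally,
\[
\E\|M_\eps-M\|_{H^{-4}}\le\sum_k|k|^{-4}\,\E|(M_\eps-M)(f_k)|\to0
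\]
by dominated convergence. \qed

\subsection{Proof of Proposition \ref{Ptight}}

\step{1} Tightness. If the processes $X_\eps$ are stationary with uniformly integrable marginals, then $\int_0^\cdot X_\eps\,ds$ is tight among continuous paths. To see this, write $|X_\eps|\le \Lambda+|X_\eps|\mathbf 1_{|X_\eps|>\Lambda}$. By Lemma \ref{Lstatic}, this applies to the drift and to the quadratic variation in Lemma \ref{Ldyn}, for $f=f_k$. Continuous martingales with tight quadratic variations are tight \cite[Theorem VI.4.13]{JS}. Hence each process $M_\eps(\cdot)(f_k)$ is tight.

Since $\|\Delta_\eps f_k\|_\infty\le C|k|^2$, Doob's inequality and Lemma \ref{Lstatic} give
\[
\E\sup_{t\le T}\big|M_\eps(t)(f_k)-M_\eps(0)(f_k)\big|^2\le C_T|k|^4 .
\]
The series $\sum_k|k|^{-4}$ converges, and $M_\eps(0)$ converges in law in $H^{-4}$. Tightness in $C([0,\infty);H^{-4})$ follows.

Let $(\Theta,M)$ be a subsequential limit. By Lemma \ref{Lstatic}, each $M_t$ has law $\mu$. By continuity, almost surely $M_t$ is a nonnegative measure for all $t$, and the paths are vaguely continuous.

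\step{2} Convergence of the coefficients. Let $f\in\cD$. Let $X_\eps$ be one of $u_\eps(f)$, $u_\eps(\Delta_\eps f)$ and $\tilde M_\eps(f^2)$, and let $X$ be its limit from Lemma \ref{Lstatic}. By (F3), $X$ is an integrable function of $M$. Given $\delta>0$, choose a bounded continuous function $\Psi$ on $H^{-4}$ with $\E|X-\Psi(M)|\le\delta$. By Lemma \ref{Lstatic},
\[
\limsup_{\eps\downarrow0}\E|X_\eps-\Psi(M_\eps)|\le\delta .
\]
By stationarity, both bounds hold at every fixed time and can be integrated in time. Since $\delta$ is arbitrary, the values $X_\eps(t)$ at finitely many times and the processes $\int_0^\cdot X_\eps\,ds$ converge jointly with $(\Theta_\eps,M_\eps)$. Their limits are $X(M_t)$ and $\int_0^\cdot X(M_s)\,ds$. In particular, the finite-dimensional distributions of $u_\eps$ converge.

\step{3} Identification. By Step 2, the martingale $N^f_\eps$ and its quadratic variation converge, jointly with $(\Theta_\eps,M_\eps)$, to $N^f$ and $A:=2\gamma^2\int_0^\cdot M_s(f^2)\,ds$. A limit in law of continuous local martingales is a local martingale in the filtration generated by the joint limit \cite[Section IX.1]{JS}. We apply this to $N^f_\eps$, and to its square minus its quadratic variation. So $N^f$ is a local martingale with quadratic variation $A$. Since $\E A_t<\infty$, it is a martingale. This is Definition \ref{Dsol} ii).

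By Lemma \ref{Ldyn}, the processes $(M_{T-t})_{t\le T}$ and $(M_t)_{t\le T}$ have the same law. This gives Definition \ref{Dsol} iii). \qed

\section{Proofs of Theorems \ref{T1} and \ref{T2}}

\subsection{Proof of Theorem \ref{T2}}
Uniqueness and the Markov property are Proposition \ref{Puniq}. Ergodicity and the spectral gap follow from Corollary \ref{Cprop} i) and ii) by the spectral theorem. Existence in case (S) follows from Proposition \ref{Ptight}. It remains to prove existence in case (T).

In that case $M$ is a probability measure, so $\cC$ consists of all smooth functions of finitely many $M(f_i)$. By the chain rule on $\cC$ and Proposition \ref{PHW}, $\|\nabla F\|^2$ is a Dirichlet form on $W$. Hence $e^{tL}$ is a symmetric Markov semigroup, and $e^{tL}1=1$. Let $(M_t)$ be the stationary Markov process with these transition operators.

Fix $f\in\cD$ and set $y(t):=\E(M_t(f)-M_0(f))^4$, which is bounded. We apply \eqref{gen} to the powers of $M(f)$ and use H\"older's inequality. Since $u(\Delta f)\in L^4(\mu)$,
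\[
y(t)\le C_f\int_0^t\big(y^{3/4}+y^{1/2}\big)\,ds\le C_f'\,t\sup_{s\le t}y(s)^{1/2}.
\]
Hence $y(t)\le(C_f't)^2$. Kolmogorov's criterion, applied to a countable dense family of $f$, yields a weakly continuous modification. Formula \eqref{gen} for $M(f)$ and $M(f)^2$ gives Definition \ref{Dsol} ii), and the symmetry of the semigroup gives iii). \qed

\subsection{Proof of Theorem \ref{T1}}
Part i) follows from Propositions \ref{Ptight} and \ref{Puniq} and from Corollary \ref{Cprop}. The limit does not depend on $a$ because Definition \ref{Dsol} involves only $\gamma$.

For part ii), let $u_\eps$ be the stationary lattice process and set $\Theta_\eps:=\rho_\eps(u_\eps(0))$. The process started from $\rho_\eps\mu_\eps$ is obtained by weighting with $\Theta_\eps$. We pass to a subsequence as in Proposition \ref{Ptight}. Let $\Psi$ be a bounded continuous function of the path of $M$ and of finitely many values $u_t(f)$. By uniform integrability,
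\[
\E[\Theta_\eps\Psi(M_\eps,u_\eps)]\to\E[\Theta\,\Psi(M,u)].
\]
The variable $\Theta$ is $\cF_0$-measurable. By the Markov property of Proposition \ref{Puniq}, the right-hand side equals $\E[\rho(M_0)\Psi(M,u)]$, where $\rho(M_0):=\E[\Theta|M_0]$. Taking $\Psi$ to depend only on $M_0$ shows that $\rho\mu$ is the assumed limit of the initial laws. So $\rho$ does not depend on the subsequence, and the whole family converges to the Markov process started from $\rho\mu$. \qed

\end{document}
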